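\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\EE{\mathbb E}
\def\PP{\mathbb P}

\title{Packing graphs of polynomial maximum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two $n$-vertex graphs pack if they can be placed on the same $n$ vertices without sharing an edge. Bollob\'as and Eldridge, and independently Catlin, conjectured that $H$ and $F$ pack whenever $(\Delta(H)+1)(\Delta(F)+1)\leq n+1$. Lin and Yang~\cite{ly} recently confirmed this when one of the maximum degrees is fixed and $n$ is large. We prove the conjecture, with its exact bound, whenever one of the graphs has maximum degree at most $n^c$, where $c>0$ is an absolute constant. The proof combines a new way of rounding fractional packings with an absorbing argument reminiscent of work of Balogh, Treglown and Wagner~\cite{btw} on randomly perturbed graphs.
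\end{abstract}
\begin{center}MSC2020: 05C35, 05C70, 05D40.\end{center}

\section{Introduction}
Which minimum degree forces an $n$-vertex graph $G$ to contain a given $n$-vertex graph $H$? The answer is well understood when $H$ can be cut into small pieces, as a Hamilton cycle or a perfect tiling can. Much less is known if we only bound the maximum degree of $H$, for then $H$ may be an expander, and cannot be embedded one piece at a time.

The problem is usually phrased in terms of the complement $F$ of $G$. A \emph{packing} of two $n$-vertex graphs $H$ and $F$ is a bijection $V(H)\to V(F)$ that sends no edge of $H$ to an edge of $F$. If one exists, we say that $H$ and $F$ \emph{pack}. Sauer and Spencer~\cite{ss} proved in 1978 that $H$ and $F$ pack if $2\Delta(H)\Delta(F)<n$. The central conjecture of the area predicts the optimal condition.

\begin{conjecture}[Bollob\'as and Eldridge~\cite{be}; Catlin~\cite{catlin}]\label{bec}
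If $H$ and $F$ are $n$-vertex graphs with $(\Delta(H)+1)(\Delta(F)+1)\leq n+1$, then $H$ and $F$ pack.
\end{conjecture}

\subsection{Packing graphs of bounded degree}
Conjecture~\ref{bec} is already deep when one of the graphs is a disjoint union of cliques. A proper colouring is \emph{equitable} if the sizes of its classes differ by at most one.

\begin{theorem}[Hajnal and Szemer\'edi~\cite{hs}]\label{hs}
Every graph of maximum degree less than $k$ has an equitable $k$-colouring.
\end{theorem}

Aigner and Brandt~\cite{ab} proved the conjecture for $\Delta(H)\leq 2$. For large $n$, Csaba, Shokoufandeh and Szemer\'edi~\cite{css} dealt with $\Delta(H)=3$, and Csaba~\cite{csaba} with bipartite $H$ of fixed maximum degree. Further cases are known under assumptions on the degeneracy~\cite{bkn} or the codegrees~\cite{ck}. Kaul, Kostochka and Yu~\cite{kky} showed that $(\Delta(H)+1)(\Delta(F)+1)\leq 0.6n+1$ suffices when both maximum degrees are at least $300$. In 2009 Kun announced a proof of the conjecture for large $n$ (see~\cite{ly}); as far as we know it has not appeared. Very recently, the case of a fixed maximum degree was resolved.

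\begin{theorem}[Lin and Yang~\cite{ly}]\label{thmly}
For every $\Delta\in\mathbb N$ there is an $n_0$ such that Conjecture~\ref{bec} holds whenever $\Delta(H)\leq\Delta$ and $n\geq n_0$.
\end{theorem}

\subsection{Packing graphs of polynomial degree}
Our main result allows the maximum degree of $H$ to be a \emph{power of $n$}, with no loss in the bound and no structural assumption on either graph.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that the following holds. If $H$ and $F$ are $n$-vertex graphs with $\Delta(H)\leq n^c$ and
$$(\Delta(H)+1)(\Delta(F)+1)\leq n+1,$$
then $H$ and $F$ pack.
\end{theorem}

The term $n+1$ cannot be increased; see Section~\ref{example}. In Conjecture~\ref{bec} the smaller maximum degree is always below $\sqrt n$, so the full conjecture is Theorem~\ref{main} with $c=1/2$. Our value of $c$ is much smaller, and we do not settle the range in which both maximum degrees exceed $n^c$. The proof uses neither Theorem~\ref{thmly} nor the Regularity lemma.

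Most of the work goes into a stability result, which says that the bound can only be tight if \emph{both} graphs contain something close to a clique of the largest possible size. A \emph{partial packing} is an injection from a subset of $V(H)$ to $V(F)$ that sends no edge to an edge. We call a graph \emph{$(d,\eta)$-sparse} if every set of at most $d$ of its vertices spans at most $(1-\eta)\binom d2$ edges.

\begin{theorem}\label{stab}
There is an absolute constant $K$ such that the following holds. Let $r,d,n\in\mathbb N$ with $r\geq3$, let $0<\eta\leq 1/r$ and set $\beta:=\eta^K$. Suppose that $n\geq1/\beta$ and $rd\leq(1+\beta)n$. Let $H$ and $F$ be $n$-vertex graphs with $\Delta(H)<r$ and $\Delta(F)<d$ such that
\begin{itemize}
\item[(a)] $H$ contains no copy of $K_r$, or
\item[(b)] $F$ is $(d,\eta)$-sparse.
\end{itemize}
Then $H$ and $F$ pack. Moreover, every partial packing defined on at most $\beta n$ vertices extends to a packing.
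\end{theorem}

For fixed $r$, results of this kind were obtained by Csaba~\cite{csaba} for bipartite $H$, and by Gan, Han and Hu~\cite{ghh} for perfect $K_r$-tilings under a condition like (b).

Theorem~\ref{stab} also settles a conjecture of Allen, B\"ottcher, Kohayakawa and Neve~\cite{abkn}. Their \emph{extension threshold} $\delta_{\rm e}(\Delta)$ is the infimum of those $\delta$ with the following property: for each $\gamma>0$ there is a $\beta>0$ so that, if $n$ is large and $G,H$ are $n$-vertex graphs with $\delta(G)\geq(\delta+\gamma)n$ and $\Delta(H)\leq\Delta$, then every embedding into $G$ of an induced subgraph of $H$ on at most $\beta n$ vertices extends to an embedding of $H$. They showed that $\Delta/(\Delta+1)\leq\delta_{\rm e}(\Delta)\leq1-1/(2\Delta)$, and conjectured that the lower bound is the truth.

\begin{corollary}
For every $\Delta\geq2$ we have $\delta_{\rm e}(\Delta)=\Delta/(\Delta+1)$.
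\end{corollary}

Indeed, let $r:=\Delta+1$, $d:=\lfloor n/r\rfloor$ and $0<\gamma\leq1/r$. If $n$ is large and $\delta(G)\geq(1-1/r+\gamma)n$, then the complement of $G$ has maximum degree at most $(1-\gamma)(d-1)$. It is therefore $(d,\gamma)$-sparse, and Theorem~\ref{stab} applies.

\subsection{Notation}
We call the vertices of $H$ \emph{positions} and the vertices of $F$ \emph{hosts}. For a host $x$ we write $N[x]$ for its closed neighbourhood in $F$, and for a set $Y$ of hosts we put $N[Y]:=\bigcup_{y\in Y}N[y]$. Closed neighbourhoods in $H$ are denoted by $N_H[v]$. The \emph{size} $|\phi|$ of a partial map $\phi$ from positions to hosts is the size of its domain. For $f,g:V(F)\to\mathbb R$ and $A\subseteq V(F)$ we write $f(A):=\sum_{x\in A}f(x)$, $|f|:=f(V(F))$ and $\langle f,g\rangle:=\sum_xf(x)g(x)$. Inequalities between functions are pointwise.

All our hierarchies are \emph{polynomial}: for $0<b\leq1/3$, the notation $a\ll b$ means that $0<a\leq b^L$ for a sufficiently large absolute constant $L$. The constants in a longer hierarchy are chosen from right to left. None of them depends on $r$.

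\smallskip

Section~\ref{secover} contains an extremal example and a sketch of the argument. The Rounding lemma is proved in Section~\ref{secround}, and the absorbers are constructed in Section~\ref{secmoves}. We prove Theorem~\ref{stab} in Section~\ref{secstab} and deduce Theorem~\ref{main} in Section~\ref{secmain}.

\section{An extremal example and overview of the proof}\label{secover}
\subsection{An extremal example}\label{example}
The following construction is well known. Let $r,d\geq3$ and $n:=rd-2$. Let $H$ be the disjoint union of $d-1$ copies of $K_r$ and one $K_{r-2}$, and let $F$ be the disjoint union of $r-1$ copies of $K_d$ and one $K_{d-2}$. Then $(\Delta(H)+1)(\Delta(F)+1)=n+2$. In a packing, each copy of $K_r$ would use one host from every component of $F$. The smallest component has too few hosts for this, so $H$ and $F$ do not pack.

Hence Theorem~\ref{main} is tight, and Theorem~\ref{stab} fails if neither (a) nor (b) is assumed.

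\subsection{Overview of the proof of Theorem~\ref{main}}
Our approach has a parallel in the work of Balogh, Treglown and Wagner~\cite{btw} on perfect $T$-tilings in a dense graph to which random edges have been added. There the random edges supply an almost perfect tiling, and the dense graph makes it perfect: an uncovered vertex is joined to a copy of $T-v$ lying in its neighbourhood, and a flexible family of such copies is set aside in advance. (The latter step builds on~\cite{bmmm}.) We divide the labour in the same way. As we have no random edges, we put the randomness into the embedding.

\emph{Absorbing.} We first embed $N_H[z]$ at random for a few scattered positions $z$. Every host $x$ is then able to take over from the image of many of these positions $z$, and the host released in this way can receive a leftover position. This form of exchange is that of B\"ottcher, Montgomery, Parczyk and Person~\cite{bmpp}, and is an instance of the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi~\cite{rrs}.

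\emph{Almost perfect packings.} Next we embed almost all remaining positions in small random rounds, in the spirit of R\"odl~\cite{rodl}. A position $v$ with $k-1$ unembedded neighbours carries a distribution $p_v$ on the hosts that gives each set $N[y]$ weight at most $1/k$. When a neighbour of $v$ is sent to $y$, we remove from $p_v$ a slice of weight $1/k$ containing $N[y]$. The main new idea is that $v$ itself is embedded not according to $p_v$, but according to the \emph{average slice} that its neighbours would remove. With this rule $p_v$ is preserved in expectation.

\emph{Balancing.} There is no room to spare, and the absorbers may distort the distributions $p_v$ by more than they can later repair. In Section~\ref{secmoves} we use (a) or (b) to find other local embeddings that cancel this distortion. These three steps prove Theorem~\ref{stab}.

To deduce Theorem~\ref{main}, let $r:=\Delta(H)+1$ and let $H'$ be obtained from $H$ by deleting all copies of $K_r$. If $H'$ is large, we pack it with a random collection of classes from an equitable colouring of $F$. If $H'$ is small, we embed it greedily. We then use Theorem~\ref{stab} to colour the sparse part of $F$, and add the near-cliques of $F$ by Hall's theorem.

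\section{The Rounding lemma}\label{secround}
We use the bounded differences inequality~\cite{mcd}: if $X$ is a function of $m$ independent random variables, each of which can change $X$ by at most $b$, then
\begin{equation}\label{mcd}
\PP(|X-\EE X|\geq t)\leq2\exp\left(-2t^2/(mb^2)\right).
\end{equation}
By a theorem of Hoeffding~\cite{hoeff}, the same bound holds if $X$ is the sum of $m$ terms sampled without replacement from a list of numbers in $[0,b]$.

In this section $r\geq3$ and $0<\xi\leq1/r$, and $H$ and $F$ are $n$-vertex graphs with $\Delta(H)<r$. A \emph{state} consists of a partial packing $\phi$, a set $U$ of positions outside the domain of $\phi$, and non-negative functions $\mu$ and $p_v$ ($v\in U$) on $V(F)$ such that, with $k_v:=|N_H[v]\cap U|$:
\begin{itemize}
\item[(S1)] $\mu\leq1/(\xi n)$, $\mu$ vanishes on the image of $\phi$, and $\mu(N[y])\leq1$ for every host $y$;
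\item[(S2)] for each $v\in U$ we have $k_vp_v\leq\mu$ and $|p_v|\leq1$, and $p_v$ vanishes on $N[\phi(u)]$ for every neighbour $u$ of $v$ in the domain of $\phi$;
\item[(S3)] $\sum_{v\in U}p_v(x)\leq1$ for every host $x$.
\end{itemize}
The \emph{value} of the state is $|\phi|+\sum_{v\in U}|p_v|-\xi n|\mu|$.

\begin{lemma}[Rounding lemma]\label{round}
Suppose that $1/n\ll\xi$. The partial packing of a state of value $s$ extends to a partial packing of size at least $s-2\xi n$.
\end{lemma}

We first show that within one round we may ignore the requirement that distinct positions receive distinct hosts. Given a state, a \emph{$\theta$-proposal} consists of a random set $U'\subseteq U$, random non-negative functions $p'_v$ ($v\in U'$), and a random map $\psi$, not necessarily injective, from a subset of $U\setminus U'$ to the hosts unused by $\phi$. Writing $Y_x:=|\psi^{-1}(x)|$, we require that:
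\begin{itemize}
\item[(P1)] $\phi\cup\psi$ sends no edge to an edge, and (S2) holds with $\phi\cup\psi$, $U'$, $p'_v$ in place of $\phi$, $U$, $p_v$;
\item[(P2)] $\EE Y_x\leq\theta$ and $\EE[Y_x(Y_x-1)]\leq\theta^2$ for every host $x$;
\item[(P3)] the proposal is a function of at most $n$ independent random variables, where the outcome at each position is determined by a fixed set of at most $r^2$ variables, and each variable lies in at most $r^2$ of these sets.
\end{itemize}
Put $p'_v:=0$ for $v\notin U'$. The \emph{coverage} of a host $x$ is $g(x):=\EE\big[Y_x+\sum_vp'_v(x)\big]$. Let $\psi^*$ be the restriction of $\psi$ to the positions $v$ with $Y_{\psi(v)}=1$.

\begin{lemma}\label{realise}
Suppose that $1/n\ll\xi,\theta$ and $\theta\leq1/3$, and consider a $\theta$-proposal. With probability at least $3/4$ we have $|\psi|-|\psi^*|\leq2\theta^2n$, and there is a state with partial packing $\phi\cup\psi^*$ and set $U'$ whose value is at least
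$$|\phi|+\sum_x\min\{1,g(x)\}-\xi n|\mu|-5\theta^2n.$$
\end{lemma}
\begin{proof}
If $g(x)>1$, multiply all the $p'_v(x)$ by a constant factor so that $g(x)=1$. Thus we may assume that $g\leq1$. Let $\pi(x):=\PP(Y_x=0)$. Since $\pi(x)\geq1-\EE Y_x$, we have $\pi(x)\geq1/2$ and $\EE\sum_vp'_v(x)\leq\pi(x)$. Set $J(x):=1/\pi(x)$ if $Y_x=0$, and $J(x):=0$ otherwise.

For a fixed function $0\leq f\leq\mu$, the sum $\langle f,J\rangle$ has mean $|f|$, and each variable changes it by at most $4r^2/(\xi n)$. Conditioning on $r^2$ of the variables therefore changes the mean by at most $\theta^2/4$. By (\ref{mcd}), even after such conditioning, $\langle f,J\rangle$ is within $\theta^2/2$ of $|f|$ with probability at least $1-n^{-2}$. We apply this to $\mu$, to the restriction of $\mu$ to each $N[y]$, and to each $p'_v$ (after conditioning on the variables that determine $p'_v$). The same bound on the differences holds for each of
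$$\sum_vp'_v(x),\qquad\frac1n\Big(|\psi|+\sum_v|p'_v|\Big),\qquad\frac1n\big(|\psi|-|\psi^*|\big),$$
so each of these is within $\theta^2/2$ of its mean with probability at least $1-n^{-2}$. The second has mean $|g|/n$, and by (P2) the third has mean at most $\theta^2$. With probability at least $3/4$ all these estimates hold.

Now define $\mu'':=(1-\theta^2)J\mu$ and $p''_v:=(1-\theta^2)Jp'_v$. The estimates give $\mu''(N[y])\leq1$ and $|p''_v|\leq1$, as well as
$$\sum_vp''_v(x)\leq(1-\theta^2)\frac{\pi(x)+\theta^2/2}{\pi(x)}\leq1.$$
They also give $|\psi^*|+\sum_v|p''_v|\geq|g|-4\theta^2n$ and $|\mu''|\leq|\mu|+\theta^2$. Together with (P1), this yields all we need except for the bound $\mu''\leq1/(\xi n)$. At each host where that bound fails, set $\mu''$ and all the $p''_v$ to zero. This reduces $\sum_v|p''_v|$ by at most $1$ and $\xi n|\mu''|$ by at least $1$, so the value does not decrease.
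\end{proof}

\begin{proof}[Proof of Lemma~\ref{round}]
Set $\tau:=\xi^4/12$ and $\theta:=\tau/\xi$. We show that if $|U|\geq\xi n$, then we can pass to a new state, extending $\phi$, so that $|U|$ drops by at least $\tau\xi n/2$ and the value by at most $6\theta^2n$. After at most $2/(\tau\xi)$ such rounds we have $|U|<\xi n$ and value at least $s-\xi n$, and so $|\phi|\geq s-2\xi n$.

Let $f_v:=k_vp_v$. Introduce a symbol $*$ with $N[*]:=\emptyset$, and regard a non-negative function on $V(F)$ of total at most $1$ as a probability distribution on $V(F)\cup\{*\}$. For $v\in U$ and $y\in V(F)\cup\{*\}$ we have $f_v(N[y])\leq\mu(N[y])\leq1$. Hence we can fix a \emph{slice} $\rho_{v,y}$ satisfying
$$0\leq\rho_{v,y}\leq f_v,\qquad\rho_{v,y}=f_v\text{ on }N[y],\qquad|\rho_{v,y}|=\min\{1,|f_v|\}.$$
By Brouwer's fixed point theorem, there are distributions $q_v$ ($v\in U$) on $V(F)\cup\{*\}$ such that $q_v=f_v$ if $k_v=1$, and otherwise
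\begin{equation}\label{fix}
q_v=\frac1{k_v-1}\sum_{u\in U:\,uv\in E(H)}\ \sum_{y\in V(F)\cup\{*\}}q_u(y)\,\rho_{v,y}.
\end{equation}
In particular, $q_v\leq f_v\leq\mu$ on $V(F)$.

Independently for each $v\in U$, declare $v$ \emph{active} with probability $\tau$ and sample $y_v$ from $q_v$. The outcome at $v\in U$ depends on the active positions in $N_H[v]\cap U$:
\begin{itemize}
\item if there are none, put $v$ into $U'$ with $p'_v:=p_v$;
\item if the only one is $u\neq v$, put $v$ into $U'$ with $p'_v:=(f_v-\rho_{v,y_u})/(k_v-1)$;
\item if the only one is $v$, and $y_v\neq*$, set $\psi(v):=y_v$.
\end{itemize}
In all other cases $v$ lies neither in $U'$ nor in the domain of $\psi$.

This is a $\theta$-proposal. Indeed, the domain of $\psi$ is independent in $H$, and $\psi(v)$ lies in the support of $p_v$. In the second case above, $u\notin U'$, the function $p'_v$ vanishes on $N[y_u]$, and $|p'_v|\leq1$ because $|f_v|\leq k_v$. So (P1) holds. Further, $Y_x$ is at most a sum of independent indicators with total mean $\tau\sum_vq_v(x)\leq\theta$, which gives (P2). Property (P3) is clear.

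Condition on there being exactly one active position in $N_H[v]\cap U$. By (\ref{fix}), the expected contribution of $v$ to the coverage is then
$$\frac1{k_v}\big(q_v+(f_v-q_v)\big)=p_v.$$
It is also $p_v$ if there is no such position. Otherwise it is zero, and this has probability at most $r^2\tau^2\leq\theta^2$. Therefore $g\leq1$ and $|g|\geq\sum_v|p_v|-\theta^2n$. By (\ref{mcd}), with probability at least $1/2$ there are at least $\tau\xi n/2$ active positions, none of which lies in $U'$. Lemma~\ref{realise} now provides the new state.
\end{proof}

\section{Some useful local embeddings}\label{secmoves}
Throughout this section
$$1/n\ll\zeta\ll\kappa\ll\eta\leq1/r\leq1/3\qquad\text{and}\qquad n=rd.$$
Moreover, $H$ and $F$ are $n$-vertex graphs with $\Delta(H)<r$ and $\Delta(F)<d$ which satisfy (a) or (b) of Theorem~\ref{stab}. Fix a position $z$. Its \emph{zone} $Z$ is the set of positions at distance at most two from $z$, so $|Z|\leq r^2$.

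A \emph{move} at $z$ is a partial packing $\psi$, possibly empty, whose domain is contained in $N_H[z]$. For $v$ in the domain, let $p^\psi_v$ be the point mass at $\psi(v)$. For any other $v\in Z$, the \emph{list} of $v$ consists of the hosts that lie in no set $N[\psi(u)]$ with $u$ an embedded neighbour of $v$, and $p^\psi_v$ is the uniform distribution on this list. If $v$ has $j$ embedded neighbours, then its list has size at least $(r-j)d\geq d$.

A random move is \emph{spread} if each host lies in its image with probability at most $2/(\zeta n)$. Its \emph{bias} is the function
$$b(x):=\EE\sum_{v\in Z}\big(p^\psi_v(x)-1/n\big).$$
Note that $\sum_xb(x)=0$ and $b\geq-r^2/n$.

\subsection{Cheap moves}
The next lemma says that we can shift weight towards any prescribed set of $\zeta n$ hosts. It is important that the gain $\kappa$ does not depend on $\zeta$.

\begin{lemma}\label{cheap}
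Let $c:V(F)\to[0,\infty)$ satisfy $|c|=n$ and vanish on a set $T$ of at least $\zeta n$ hosts. Then some spread random move has bias $b$ with $\langle c,b\rangle\leq-\kappa$.
\end{lemma}
\begin{proof}
Define the \emph{cost} of a move $\psi$ to be $\sum_{v\in Z}(\langle c,p^\psi_v\rangle-1)$. We seek a spread random move of expected cost at most $-\kappa$. A position whose list has size at least $\ell d$ contributes at most $r/\ell-1$ to the cost. In particular, a position with one embedded neighbour contributes at most $1/(r-1)$. The empty move has cost zero.

Write $|N[y]|=(1-\lambda(y))d$. Choose $y_0\in T$ uniformly at random. For $i=0,1$, let $y_{i+1}$ equal each member of $N[y_i]$ with probability $1/d$; with the remaining probability $\lambda(y_i)$ the walk dies. Terms involving an undefined $y_i$ are taken to be zero. By induction $\PP(y_i=x)\leq1/(\zeta n)$ for every host $x$. Each random move below uses at most two of the $y_i$ on a specified event and is empty otherwise, so it is spread.

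If some $u\in N_H[z]$ has degree at most $r-2$, then $u\mapsto y_0$ has cost at most $-1/(r-1)$ and we are done. So assume that all positions in $N_H[z]$ have degree $r-1$. With $c'(y):=c(N[y])/d\leq r$, the move $z\mapsto y$ has cost
$$c(y)+(r-1)\frac{r-c'(y)}{r-1+\lambda(y)}-r\leq c(y)+(r-c'(y))\Big(1-\frac{\lambda(y)}r\Big)-r\leq c(y)-\frac{c'(y)}2-\lambda(y).$$
We may assume that both $z\mapsto y_0$ and $z\mapsto y_1$ have expected cost greater than $-\kappa$. Since $c(y_0)=0$ and $\EE c'(y_i)=\EE c(y_{i+1})$, it follows that
\begin{equation}\label{walk}
\EE c(y_1)\leq2\kappa,\qquad\EE c(y_2)\leq6\kappa,\qquad\PP(y_2\text{ is undefined})\leq4\kappa.
\end{equation}
Set $\omega:=\PP(y_2\in N[y_0])=\EE|N[y_0]\cap N[y_1]|/d$.

\smallskip
\noindent\textbf{Case 1:} \emph{$N_H[z]$ is a clique.}
Then (b) holds, so $N[y_0]$ contains at most $d+(1-\eta)d(d-1)$ ordered pairs of equal or adjacent hosts. Hence $\omega\leq1-\eta/2$. Let $\nu:=\eta/(4r)$. Given $y_0$, the probability that $y_2=x$ is $|N[y_0]\cap N[x]|/d^2$. So the probability that $|N[y_0]\cap N[y_2]|<\nu d$ is at most $n\nu/d=\eta/4$. Thus, with probability at least $\eta/5$, the host $y_2$ is defined, $y_2\notin N[y_0]$ and $|N[y_0]\cap N[y_2]|\geq\nu d$. On this event send two positions of the clique to $y_0$ and $y_2$. The other $r-2$ have lists of size at least $(r-2+\nu)d$, so the cost is at most
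$$c(y_2)+\frac{(r-2)r}{r-2+\nu}-r\leq c(y_2)-\nu.$$

\noindent\textbf{Case 2:} \emph{$z$ has non-adjacent neighbours $u,u'$, and $\omega\leq0.9$.}
With probability at least $1/20$, the host $y_2$ is defined and lies outside $N[y_0]$. On this event send $z$ to $y_0$ and $u$ to $y_2$. The number $s$ of common neighbours of $z$ and $u$ is at most $r-3$, so the cost is at most
$$c(y_2)-2+\frac{2(r-2-s)}{r-1}+\frac{2s}{r-2}=c(y_2)-\frac{2(r-2-s)}{(r-1)(r-2)}\leq c(y_2)-\frac2{r^2}.$$

\noindent\textbf{Case 3:} \emph{$z$ has non-adjacent neighbours $u,u'$, and $\omega>0.9$.}
By Markov's inequality, with probability at least $0.6-1/d\geq1/2$, the host $y_1$ is defined, $y_1\neq y_0$ and $|N[y_0]\cap N[y_1]|\geq3d/4$. On this event send $u$ to $y_0$ and $u'$ to $y_1$. The $s\geq1$ common neighbours of $u$ and $u'$ have lists of size at least $(r-5/4)d$, so the cost is at most
$$c(y_1)-2+\frac{2(r-1-s)}{r-1}+\frac{5s}{4r-5}=c(y_1)-\frac{s(3r-5)}{(r-1)(4r-5)}\leq c(y_1)-\frac1{2r}.$$

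By (\ref{walk}), and as $\kappa\ll\eta\leq1/r$, the expected cost is at most $-\kappa$ in each case.
\end{proof}

\subsection{Absorbing moves}
Let $x$ be a host and $Y$ a set of at most $r-1$ hosts. A move $\psi$ at $z$ is \emph{$(x,Y)$-absorbing} if its domain is all of $N_H[z]$, if $\psi(z)\notin N[Y]$, and if $\psi(u)\notin N[x]$ for every neighbour $u$ of $z$.

\begin{lemma}\label{absorb}
There is a spread random move with bias $b\leq r^3/n$ which, for each pair $(x,Y)$, is $(x,Y)$-absorbing with probability at least $\eta^5$.
\end{lemma}
\begin{proof}
List $N_H[z]$ as $v_1=z,v_2,\dots,v_t$, where $t\leq r$. If $t=r$ and $N_H[z]$ is not a clique, arrange that $v_{r-1}v_r\notin E(H)$. For $i=1,\dots,r-2$ in turn, choose $y_i$ uniformly from the hosts outside $N[\{y_1,\dots,y_{i-1}\}]$. Then choose $y_{r-1}$ and $y_r$ independently and uniformly from $W:=V(F)\setminus N[\{y_1,\dots,y_{r-2}\}]$. Let $\psi$ be the map $v_i\mapsto y_i$ ($i\leq t$) if this is a partial packing, and the empty move otherwise. Each $y_i$ takes any given value with probability at most $1/(2d)$. Hence $\psi$ is spread and $\EE p^\psi_v\leq1/d$ for all $v\in Z$, which gives $b\leq r^3/n$.

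Fix $(x,Y)$. The probability that $y_1\notin N[Y]$ and $y_2,\dots,y_{r-2}\notin N[x]$ is at least
$$\frac1r\prod_{i=2}^{r-2}\frac{r-i}{r-i+1}=\frac2{r(r-1)}.$$
Since $|W\setminus N[x]|\geq d$, this set contains at least $\eta d^2/2$ ordered pairs of distinct hosts, which can be taken to be non-adjacent if (b) holds. With probability at least $\eta/(2r^2)$, the pair $(y_{r-1},y_r)$ is one of them. If all these events occur then $\psi$ is $(x,Y)$-absorbing, because $N_H[z]$ can only span a $K_r$ when (b) holds.
\end{proof}

We now mix the two kinds of move so that the bias almost vanishes.

\begin{lemma}\label{balance}
There is a spread random move which, for each pair $(x,Y)$, is $(x,Y)$-absorbing with probability at least $\kappa^2$, and whose bias $b$ satisfies $\sum_y\max\{0,-b(y)\}\leq2r^2\zeta$.
\end{lemma}
\begin{proof}
Set $\sigma:=\kappa/(2r^3)$. Consider the random moves that follow Lemma~\ref{absorb} with probability $\sigma$, and follow an arbitrary spread random move otherwise. They are all spread and, since $\sigma\eta^5\geq\kappa^2$, have the required absorbing property. Their biases form a compact convex set $\mathcal B$. By the minimax theorem, it suffices to find, for each $w:V(F)\to[0,1]$, some $b\in\mathcal B$ with $-\langle w,b\rangle\leq2r^2\zeta$.

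Let $T$ consist of $\lceil\zeta n\rceil$ hosts on which $w$ is largest, and let $t:=\min_Tw$. Write $w=t+w'-c$, where $w':=\max\{0,w-t\}$ and $c:=\max\{0,t-w\}$. Then $c$ vanishes on $T$. If $c\neq0$, apply Lemma~\ref{cheap} to $nc/|c|$ to obtain $b\in\mathcal B$ with
$$\langle c,b\rangle\leq\big(\sigma r^3-(1-\sigma)\kappa\big)|c|/n\leq0.$$
If $c=0$, take any $b\in\mathcal B$. As $w'\leq1$ vanishes outside $T$, in both cases
$$-\langle w,b\rangle=\langle c,b\rangle-\langle w',b\rangle\leq|T|r^2/n\leq2r^2\zeta.\qedhere$$
\end{proof}

\section{Proof of Theorem~\ref{stab}}\label{secstab}
Choose powers $\kappa,\zeta,\gamma,\xi$ of $\eta$, and then $K$, so that
$$1/n\leq\beta\ll\xi\ll\gamma\ll\zeta\ll\kappa\ll\eta.$$
Let $\phi_0$ be a partial packing whose domain $S$ has size at most $\beta n$. We may assume that $F$ has an edge, so $d\geq2$. If $rd<n$, increase $d$ to $\lceil n/r\rceil$; this preserves (b), by averaging. Next add isolated \emph{dummy} vertices to $H$ and $F$ until both have $rd$ vertices. This preserves (a) and (b). From now on $n=rd$ denotes the new order. Each graph has at most $r\beta n$ dummy vertices.

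Greedily choose $\lfloor\gamma n\rfloor$ positions, called \emph{centres}, at pairwise distance at least five. Their zones are disjoint.

\begin{claim}\label{almost}
There is a partial packing $\phi$ of size at least $(1-3r^2\zeta\gamma)n$ such that, for each pair $(x,Y)$, the restriction of $\phi$ to $N_H[z]$ is $(x,Y)$-absorbing for at least $\kappa^2\gamma n/3$ centres $z$.
\end{claim}
\begin{proof}
Start from the state with empty partial packing, $U=V(H)$, $\mu\equiv1/d$ and $p_v\equiv1/n$. Independently at each centre, sample the random move of Lemma~\ref{balance}. Let $\psi$ be the union of these moves and $U'$ the set of positions outside its domain. For $v\in U'$ in the zone of a centre, let $p'_v$ be uniform on the list of $v$. For all other $v\in U'$, let $p'_v:=p_v$.

This is a $\theta$-proposal with $\theta:=2\gamma/\zeta$. For (P1), note that if $v\in U'$ has $j$ embedded neighbours then $|N_H[v]\cap U'|\leq r-j$ and $p'_v\leq1/((r-j)d)$. Property (P2) holds because the moves are spread, injective and independent, and (P3) is clear. The coverage $g$ equals $1$ plus the sum of the biases, so
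$$\sum_x\min\{1,g(x)\}\geq n-2r^2\zeta\gamma n.$$

There are at most $(n+1)^r$ pairs $(x,Y)$. By (\ref{mcd}), with probability at least $1/2$ each of them has at least $\kappa^2\gamma n/2$ absorbing moves. Fix an outcome for which this and the conclusion of Lemma~\ref{realise} both hold. At most $2\theta^2n\leq\kappa^2\gamma n/6$ of the moves are not contained in $\psi^*$. By Lemma~\ref{round}, $\psi^*$ extends to a partial packing of size at least
$$\big(1-2r^2\zeta\gamma-r\xi-5\theta^2-2\xi\big)n\geq(1-3r^2\zeta\gamma)n.\qedhere$$
\end{proof}

Delete from $\phi$ every assignment that involves a dummy vertex, a position in or adjacent to $S$, or a host in $\phi_0(S)$. There are at most $4r\beta n$ of these. Then add the assignments of $\phi_0$. We obtain a partial packing of the original graphs that extends $\phi_0$ and omits at most $4r^2\zeta\gamma n<\kappa^2\gamma n/4$ positions. Call a centre $z$ \emph{intact} if no assignment on $N_H[z]$ was deleted. Each pair $(x,Y)$ has absorbing moves at $\kappa^2\gamma n/4$ or more intact centres.

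We insert the omitted positions one at a time. Let $v$ be an omitted position, $x$ an unused host, and $Y$ the set of current images of neighbours of $v$. Choose an intact centre $z$, not chosen before, whose move is $(x,Y)$-absorbing. Send $v$ to the current image of $z$, and send $z$ to $x$. All neighbours of $z$ are embedded, so $v$ is not one of them. Their images have never changed, since only centres are moved. Hence the result is again a partial packing extending $\phi_0$, and in the end we obtain a packing. \qed

\section{Proof of Theorem~\ref{main}}\label{secmain}
We begin with a consequence of Theorem~\ref{stab} for equitable colourings. When the colour classes are very small we use the Tutte--Berge formula instead (see~\cite{lp}): if a largest matching in a graph $\Gamma$ has $t$ edges, then there is a set $S$ such that $\Gamma-S$ has $|S|+|\Gamma|-2t$ odd components.

\begin{lemma}\label{colour}
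Let $k\geq0$ and $1/d\ll\eta\leq1/(k+3)$. Let $G$ be a $(d,\eta)$-sparse graph with $\Delta(G)<d$ and $kd-1\leq|G|\leq(k+0.1)d$. Then there is a set $R$ of at most two vertices with the following property. If $d-1/\eta\leq m\leq d$, and $Q\subseteq V(G)\setminus R$ satisfies $|Q|\leq1/\eta$ and $|G-Q|\geq km$, then $G-Q$ has an equitable $m$-colouring.
\end{lemma}
\begin{proof}
Let $1/d\ll\nu\ll\eta$. By sparseness,
\begin{equation}\label{clique}
\text{every clique in $G$ has at most $(1-\eta/3)d$ vertices.}
\end{equation}

If $k\neq2$, let $R:=\emptyset$. If $k=2$, we choose $R$ so that the complement $\overline G$ stays connected whenever at most $4\nu d$ vertices outside $R$ are deleted. Note that $\overline G$ is connected, since $\delta(\overline G)\geq|G|-d\geq(|G|-1)/2$. We may assume that some set $Q_0$ of at most $4\nu d$ vertices disconnects it. Then $\overline G-Q_0$ has exactly two components, each with at most $1.11d$ vertices and minimum degree at least $0.99d$. Add each vertex of $Q_0$ to a component in which it has at least $0.49d$ neighbours. Each of the two resulting parts stays connected after the deletion of any $4\nu d$ vertices. Let $R$ consist of the ends of an edge of $\overline G$ between the parts.

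Now let $m$ and $Q$ be given, and write $|G-Q|=km+b$. Then $0\leq b\leq d/9$, so the case $k=0$ is trivial.

Suppose that $k=1$. We need a matching of size $b$ in $\Gamma:=\overline G-Q$. If there is none, then for some $S$ the graph $\Gamma-S$ has more than $|S|+m-b>|\Gamma|/2$ components. One of them is a single vertex, so $|S|\geq\delta(\Gamma)\geq m+b-d$. Taking a vertex from each component gives a clique in $G$ of size at least $2m-d\geq d-2/\eta$, contrary to (\ref{clique}).

Next suppose that $k\geq2$ and $b\geq\nu d$. Add to $G-Q$ a disjoint clique on $m-b\leq(1-\nu)d$ new vertices. A set of at most $d$ vertices, $i$ of them new, spans at most $\binom d2-i(d-i)$ edges, and also at most $(1-\eta)\binom d2+\binom i2$ edges. Using the first bound for $i\geq\nu d$ and the second otherwise, we see that the new graph is $(d,\nu)$-sparse. By Theorem~\ref{stab} it packs with $m$ disjoint copies of $K_{k+1}$. Each resulting colour class contains at most one new vertex, so we obtain an equitable $m$-colouring of $G-Q$.

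Finally, suppose that $k\geq2$ and $b<\nu d$. We remove from $G-Q$, one after another, $b$ independent sets of size $k+1$ that avoid $R$. This is possible: after $k-1$ vertices of such a set have been chosen greedily, at least $(1-(k+2)\nu)d$ candidates remain, and by (\ref{clique}) two of them are non-adjacent. The remaining graph $G'$ has $k(m-b)$ vertices. If $k\geq3$, it packs with $m-b$ disjoint copies of $K_k$ by Theorem~\ref{stab}, and we are done.

If $k=2$, we need a perfect matching in $\Gamma:=\overline{G'}$. This graph is connected by the choice of $R$, it has even order at most $2d$, and $\delta(\Gamma)\geq(1-3\nu)d$. If it has no perfect matching, then deleting some $s\geq1$ vertices leaves at least $s+2$ components. Hence $s\leq(1-\eta/3)d$ by (\ref{clique}), and
$$(s+2)\big((1-3\nu)d-s\big)\leq2d.$$
The left-hand side is concave in $s$, and exceeds $2d$ both at $s=1$ and at $s=(1-\eta/3)d$. This is a contradiction.
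\end{proof}

Let $H$ and $F$ be as in Theorem~\ref{main}. If $\Delta(H)\leq1$ then the Sauer--Spencer theorem applies, so assume that $r:=\Delta(H)+1\geq3$. Set $d:=\lfloor(n+1)/r\rfloor$. Then
$$\Delta(F)<d\qquad\text{and}\qquad rd-1\leq n\leq rd+r-2.$$
If $c$ is small enough, we can choose powers $\alpha,\eps,\eta$ of $1/r$ with
$$1/n\ll\eta\ll\eps\ll\alpha\ll1/r.$$
Each copy of $K_r$ in $H$ is a component. Let $m$ be the number of these copies, and let $H'$ be the rest of $H$. Thus $H'$ is $K_r$-free and has $h:=n-mr$ vertices.

\begin{claim}
If $h\geq1/\alpha$, then $H$ and $F$ pack.
\end{claim}
\begin{proof}
By Theorem~\ref{hs}, $F$ has an equitable $d$-colouring, and hence $q:=\lfloor n/r\rfloor$ disjoint independent sets of size $r$. Send the copies of $K_r$ to $m$ of these sets, chosen uniformly at random, and let $Q$ be the set of the $h$ remaining hosts. Let $\beta:=r^{-K}$, with $K$ as in Theorem~\ref{stab}.

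Condition on a given host lying in $Q$. Its degree in $F[Q]$ is at most $r$ plus a sum of at most $q-m\leq h/r$ terms, sampled without replacement from at least $q-1$ numbers in $[0,r]$ whose total is at most $d-1\leq q$. This sum has mean at most $h/r+2$. By Hoeffding's form of (\ref{mcd}), the degree is at least $(1+\beta/2)h/r$ with probability at most $2\exp(-\beta^2h/(8r^3))<1/h$. So for some choice of $Q$ we have $\Delta(F[Q])<d':=\lceil(1+\beta/2)h/r\rceil$. As $rd'\leq(1+\beta)h$, Theorem~\ref{stab}(a) shows that $H'$ and $F[Q]$ pack.
\end{proof}

From now on assume that $h<1/\alpha$, and note that $d-m=\lfloor(h+1)/r\rfloor\leq h$. We separate the near-cliques of $F$ from its sparse part. This is a version of Reed's decomposition~\cite{reed}, and we include the short proof.

\begin{claim}\label{decomp}
There is a partition of $V(F)$ into sets $B,A_1,\dots,A_\ell$, where $0\leq\ell\leq r$ and $|A_1|\geq\dots\geq|A_\ell|$, such that:
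\begin{itemize}
\item[(i)] $(1-5\eta)d\leq|A_j|\leq(1+5\eta)d$, and at most $7\eta d^2$ edges leave $A_j$;
\item[(ii)] each host in $A_j$ has at most $0.31d$ neighbours outside $A_j$, and each host outside $A_j$ has at most $0.71d$ neighbours in $A_j$;
\item[(iii)] $F[B]$ is $(d,\eta)$-sparse.
\end{itemize}
\end{claim}
\begin{proof}
Call a set $D$ of at most $d$ hosts \emph{dense} if it spans more than $(1-\eta)\binom d2$ edges. Let $\widehat D$ consist of all hosts with at least $0.7d$ neighbours in $D$. Summing degrees over $D$ shows that $|D|\geq(1-\eta)d$, that at most $\eta d^2$ edges leave $D$, and that $|D\setminus\widehat D|\leq4\eta d$. It follows that $|\widehat D\setminus D|\leq2\eta d$, and that $\widehat D$ satisfies (i) and (ii).

Take a maximal family of dense sets, any two of which share fewer than $d/2$ hosts. Let $D\neq D'$ be members. Every pair in $(D\cap D')\times(D'\setminus D)$ is an edge leaving $D$ or a non-edge of $D'$, so $|D\cap D'|\leq4\eta d$. Since $\Delta(F)<d$, the sets $\widehat D$ and $\widehat{D'}$ are disjoint. Let $A_1,\dots,A_\ell$ be the sets $\widehat D$ for $D$ in the family; then $\ell\leq r$ by (i). Every dense set shares at least $d/2$ hosts with a member of the family, and therefore meets some $A_j$. This gives (iii).
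\end{proof}

Set $k:=r-\ell$ and $s_j:=\max\{0,|A_j|-d\}$. The complement of $F[A_j]$ has minimum degree at least $s_j$ and at least $2s_j$ vertices, so it contains a matching of size $s_j$. Fix such a matching for each $j$, and call its edges \emph{couples}. A host is \emph{special} if it belongs to a couple, or if it has at least $\eps d$ neighbours in some $A_j$ that does not contain it. By Claim~\ref{decomp}(i), there are at most $10r\eta d+7r\eta d/\eps\leq\eps d/4$ special hosts.

Define an auxiliary graph $G$ whose vertices are the hosts in $B$ and the couples, where couples are regarded as special. Two vertices of $G$ are adjacent if $F$ has an edge between them, or if both are special.

\begin{claim}\label{aux}
The graph $G$ is $(d,\eta^2)$-sparse, $\Delta(G)<d$ and $kd-1\leq|G|\leq(k+0.1)d$.
\end{claim}
\begin{proof}
We have $|G|=n-\sum_j\min\{|A_j|,d\}$, which gives the bounds on $|G|$. A non-special vertex has no more neighbours in $G$ than in $F$. A special host in $B$ has at most $(1-\eps)d$ neighbours in $F[B]$, and a couple has at most $0.62d$ neighbours in $B$. So every special vertex has degree at most $(1-\eps/2)d$ in $G$.

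Consider a set of at most $d$ vertices of $G$. If at least $\eta d/4$ of them are special, then its degree sum is at most $d(d-1)-\eta\eps d^2/10\leq(1-\eta^2)d(d-1)$. Otherwise, by Claim~\ref{decomp}(iii), it spans at most $(1-\eta)\binom d2+\eta d(d-1)/4=(1-\eta/2)\binom d2$ edges.
\end{proof}

Let $R$ be the set given by Lemma~\ref{colour}, applied to $G$ with $\eta^2$ in place of $\eta$.

\begin{claim}\label{small}
There is a partial packing with domain $V(H')$ whose image $Q$ avoids $R$ and all special hosts, and such that for each $j\leq\ell$,
$$t_j:=\min\{|A_j|,d\}-|A_j\cap Q|\leq m.$$
\end{claim}
\begin{proof}
By Theorem~\ref{hs}, $H'$ has an equitable $r$-colouring with classes $J_1,\dots,J_r$, listed in non-increasing order of size. Each has size at least $d-m$, except that $|J_r|=d-m-1$ if $n=rd-1$. In that case, either $\ell<r$ or $|A_r|\leq d-1$. So $\min\{|A_j|,d\}-|J_j|\leq m$ for all $j\leq\ell$.

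Enlarge $J_1,\dots,J_\ell$ as far as possible while keeping them disjoint and independent, and let $J_0$ consist of the remaining vertices of $H'$. Each vertex of $J_0$ has a neighbour in each of $J_1,\dots,J_\ell$, and so has at most $k-1$ neighbours in $J_0$. In particular, $J_0=\emptyset$ if $k=0$. Since $|B|\geq(k-0.1)d$, we can greedily embed $J_0$ into non-special hosts of $B\setminus R$. Then, for $j=1,\dots,\ell$, we greedily embed $J_j$ into non-special hosts of $A_j$. This succeeds because each previously embedded neighbour lies on a non-special host outside $A_j$, and so rules out fewer than $\eps d$ hosts of $A_j$.
\end{proof}

It remains to partition $V(F)\setminus Q$ into $m$ independent sets of size $r$. We have
$$|G-Q|+\sum_{j\leq\ell}t_j=n-h=mr,$$
so $|G-Q|\geq km$ by Claim~\ref{small}. Hence Lemma~\ref{colour} gives an equitable $m$-colouring of $G-Q$.

For $j=1,\dots,\ell$ in turn, give one \emph{$j$-token} to each of the $t_j$ colour classes for which the size plus the number of tokens is currently smallest. These quantities always differ by at most one, so in the end they all equal $r$. If a class contains a couple from $A_j$ and holds a $j$-token, replace the couple by its two hosts and remove the token. If a class contains a couple from $A_j$ but holds no $j$-token, replace the couple by one of its hosts. The classes are now disjoint independent sets in $F$. For each class, the size plus the number of tokens is still $r$, and
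\begin{equation}\label{inv}
\text{the special hosts of a class, if there is more than one, form a couple.}
\end{equation}
Let $X_j$ be the set of hosts in $A_j\setminus Q$ that lie in no class, and let $\mathcal C_j$ be the set of classes that still hold a $j$-token. By construction $|X_j|=|\mathcal C_j|\geq0.98d$, and no class in $\mathcal C_j$ meets $A_j$.

For $j=1,\dots,\ell$ in turn, we add one host of $X_j$ to each class in $\mathcal C_j$. Say that $x\in X_j$ and $I\in\mathcal C_j$ \emph{clash} if $x$ has a neighbour in $I$, or if $x$ is special and $I$ contains a special host. By Claim~\ref{decomp}(ii) and (\ref{inv}), each host clashes with at most $(0.31+\eps)d$ classes, and each class clashes with at most $(0.71+r\eps+\eps)d\leq0.72d$ hosts. By Claim~\ref{decomp}(i), there are at most $(7\eta+\eps^2)d^2$ clashes in total.

Suppose that there is no clash-free perfect matching between $X_j$ and $\mathcal C_j$. By Hall's theorem, there are non-empty sets $X\subseteq X_j$ and $\mathcal C\subseteq\mathcal C_j$ with $|X|+|\mathcal C|>0.98d$ such that every pair in $X\times\mathcal C$ clashes. Both sets have size at most $0.72d$, and hence at least $0.26d$. This gives too many clashes. So the matching exists, and adding hosts along it keeps the classes independent and preserves (\ref{inv}).

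After the last step the classes partition $V(F)\setminus Q$ into $m$ independent sets of size $r$. Sending the $m$ copies of $K_r$ in $H$ to these sets extends the partial packing of Claim~\ref{small} to a packing of $H$ and $F$. \qed

\end{document}
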